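\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{setup}[equation]{Setup}
\newtheorem{example}[equation]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\defi}[1]{\textsf{#1}}

\title{Bigraded linear relations and the Eisenbud--Harris conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a bigraded form of Castelnuovo's Lemma. We deduce the Eisenbud--Harris conjecture on points of $\PP^r$ imposing $2r+m$ conditions on quadrics, for every $m$ and all $r\ge 250m^2$, together with the corresponding bound on the genus of projective curves.
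\end{abstract}

\maketitle

\section{Introduction}

The quadrics through a projective scheme, and the linear syzygies among them, often reveal a variety of small degree containing it. The prototype is Castelnuovo's Lemma: if at least $2r+3$ points of $\PP^r$ in linearly general position impose only $2r+1$ conditions on quadrics, then they lie on a rational normal curve. Green recast this as a statement about the length of a linear strand \cite{green84}. Questions on finite sets of points also motivated the conjectures in \cite{EK}, which led to Green's Linear Syzygy Theorem \cite{green99} and to its multigraded extension by Brown and Erman \cite{BE}. In this paper we use linear relations in a bigraded ring to study what happens when the number of conditions is larger than $2r+1$.

The expected answer is the central conjecture of higher Castelnuovo theory. To state it, fix $r$, $d$ and $\alpha$, put $s=r+\alpha-1$, write $d-1=qs+\epsilon$ with $0\le\epsilon<s$, and set
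\[
\pi_\alpha(d,r)=\binom q2s+q(\epsilon+\alpha)+\max\left\{0,\left\lfloor\frac{\epsilon+\alpha-r+2}{2}\right\rfloor\right\}.
\]
The number $\pi_0(d,r)$ is Castelnuovo's bound for the genus of a curve of degree $d$ in $\PP^r$.

\begin{conj}[Eisenbud--Harris; see {\cite[Chapter 3]{harris}} and \cite{EGH}]\label{conj}
Let $1\le m,\alpha\le r-2$.
\begin{enumerate}
\item If $\Gamma\subseteq\PP^r$ is a set of at least $2r+2m+1$ points in uniform position that imposes at most $2r+m$ conditions on quadrics, then $\Gamma$ lies on a curve of degree at most $r+m-1$.
\item A nondegenerate integral curve in $\PP^r$ of degree $d\ge 2r+2\alpha-1$ and arithmetic genus greater than $\pi_\alpha(d,r)$ lies on a surface of degree at most $r+\alpha-2$.
\end{enumerate}
\end{conj}

Part (1) is Castelnuovo's Lemma for $m=1$, and it is due to Fano \cite{fano} and Eisenbud--Harris \cite{harris} for $m=2$. Petrakiev \cite{petrakiev} proved the case $m=3$, and obtained results for $m=4$, under a monodromy hypothesis that holds for hyperplane sections of curves. Eisenbud and Harris proved (2) for $\alpha=1$, and for every $\alpha$ when $d$ is large ($d\ge2^{r+1}$ if $r\ge8$). Chiantini, Ciliberto and Di Gennaro \cite{CCD} extended the large degree result to surfaces of any degree. These large degree arguments apply B\'ezout's Theorem in $\PP^r$, so they do not reach numbers of points comparable to $r$. We know of no earlier proof of (1), with the conjectured number of points, for any $m\ge5$.

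\subsection*{Results}
We prove both parts of Conjecture~\ref{conj} for all $m$ and $\alpha$, once $r$ exceeds a quadratic bound.

\begin{thm}\label{mainpoints}
Let $m\ge1$ and $r\ge250m^2$. Let $\Gamma\subseteq\PP^r$ be a set of at least $2r+2m+1$ points in uniform position that imposes at most $2r+m$ conditions on quadrics. There is an integral curve $X$ of degree at most $r+m-1$ that lies on every quadric through $\Gamma$ and contains all but at most $2(r+m-1-\deg X)$ points of $\Gamma$. In particular, adding lines to $X$ gives a curve of degree at most $r+m-1$ containing $\Gamma$.
\end{thm}

Points of $\Gamma$ off $X$ can occur; see Example~\ref{ex:line}.

\begin{thm}\label{maincurves}
Let $\alpha\ge1$ and $r\ge250\alpha^2$. A nondegenerate integral curve in $\PP^r$ of degree $d\ge2r+2\alpha-1$ and arithmetic genus greater than $\pi_\alpha(d,r)$ lies on an integral surface of degree at most $r+\alpha-2$.
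\end{thm}

Together with the large degree theorem of Eisenbud and Harris, this leaves Conjecture~\ref{conj}(2) open for only finitely many pairs $(r,d)$ for each $\alpha$. We do not prove the conjecture in the full range $m,\alpha\le r-2$, and we have not tried to optimize the constant $250$.

Both theorems come from a statement about a product of projective spaces.

\begin{thm}[Bigraded Castelnuovo Lemma]\label{bigraded}
Let $a\ge2$, $\delta=2a-3$ and $b\ge60\delta^2$. Let $\Gamma\subseteq\PP^{a-1}\times\PP^{b-1}$ be a set of $N\ge2b$ points that each projection maps bijectively onto a set in linearly general position. Suppose that $\Gamma$ imposes $h\le b+\delta$ conditions on forms of bidegree $(1,1)$.
\begin{enumerate}
\item There is an integral curve that contains all but at most $59\delta^2$ points of $\Gamma$, and on which every form of bidegree $(1,1)$ through $\Gamma$ vanishes.
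\item Its image $X\subseteq\PP^{b-1}$ is a nondegenerate curve. If $T\subseteq\Gamma$ is a subset, possibly empty, whose span in $\PP^{b-1}$ is disjoint from $X$, then $\deg X+|T|\le h-a$.
\end{enumerate}
\end{thm}

Write $A$ and $B$ for the linear forms on the two factors. The forms in Theorem~\ref{bigraded}(1) are the linear relations of the $\Sym(A)$-module generated by $B$ in the coordinate ring of $\Gamma$. The Linear Syzygy Theorem concerns the rank one tensors \emph{in} such a space of relations, and it is strongest when there are many variables and few generators. We have few variables and many generators, and we study the rank one tensors that \emph{annihilate} the relations. To prove Theorem~\ref{mainpoints}, we take for $A$ the space of linear dependencies among the conditions that $2r+2m+1$ points impose on quadrics. It has dimension $m+1$, independently of $r$.

Several ideas are borrowed. Passing to a space of dependencies is a form of the Gale transform \cite{EP}. Lemma~\ref{petridis} adapts an argument of Petridis on sumsets \cite{petridis}; see \cite{lecouvey} for linear versions. Extracting a curve from a slowly growing Hilbert function follows \cite{BGM}. The analogy between Castelnuovo's Lemma and inverse theorems for sumsets appears in \cite{MZ}, and our results are algebraic counterparts of theorems modulo a prime such as \cite{SZ}.

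\subsection*{Notation}
We work over an algebraically closed field $\kk$ of characteristic $0$. The Hilbert function of $Z\subseteq\PP^r$ is $h_Z$, and the span of $Z$ is $\langle Z\rangle$. A finite set $\Gamma$ spanning $\PP^r$ is in \defi{uniform position} if $h_{\Gamma'}(t)=\min\{|\Gamma'|,h_\Gamma(t)\}$ for all $t$ and all $\Gamma'\subseteq\Gamma$. We write $\PP(A)$ for the projective space whose linear forms are $A$, and $A_x\subseteq A$ for the forms vanishing at $x\in\PP(A)$. For spaces $P,Q$ of functions or sections, $PQ$ is the span of all products.

\section{Background on products of linear series}

Let $\Gamma$ be a set with $N$ elements and $\kk^\Gamma$ its algebra of functions. We call a subspace $U\subseteq\kk^\Gamma$ \defi{uniform} if the restriction $U\to\kk^{\Gamma'}$ has maximal rank for every $\Gamma'\subseteq\Gamma$. A nonzero element of a uniform space $U$ has fewer than $\dim U$ zeros. The orthogonal complement $U^\perp$ for the pairing $\sum_{p}f(p)g(p)$ is again uniform, since a nonzero element of $U^\perp$ cannot be supported on $\dim U$ points.

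For $\Gamma\subseteq\PP^r$, we fix a vector representing each point. The linear forms then give a subspace $U\subseteq\kk^\Gamma$, and $h_\Gamma(t)=\dim U^t$. Linearly general position means that $U$ is uniform, and uniform position means that every $U^t$ is uniform.

The next two lemmas are standard.

\begin{lemma}\label{CD}\leavevmode
\begin{enumerate}
\item If $U\subseteq\kk^\Gamma$ is uniform and nonzero, and the elements of $V\subseteq\kk^\Gamma$ have no common zero, then $\dim UV\ge\min\{N,\ \dim U+\dim V-1\}$.
\item If $U$ and $V$ are nonzero finite dimensional subspaces of the function field of a curve, then $\dim UV\ge\dim U+\dim V-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose $I\subseteq\Gamma$ such that $V\to\kk^I$ is bijective, and a disjoint set $J$ with $\min\{\dim U-1,\ N-\dim V\}$ elements. For $p\in I\cup J$, some $u_p\in U$ vanishes on $J\setminus\{p\}$ but not at $p$. Choose $v_p\in V$ with $v_p(p)\ne0$, and vanishing on $I\setminus\{p\}$ if $p\in I$. The products $u_pv_p$ restrict to a triangular basis of $\kk^{I\cup J}$. For (2), count orders of vanishing at a smooth point.
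\end{proof}

\begin{lemma}\label{section}
Let $L$ be a line bundle of degree $d$ on a smooth connected projective curve. Let $P\subseteq H^0(L)$ be base point free of dimension at least $3$, and suppose that it defines a birational map onto its image. Let $Q\ne0$ be a space of sections of a line bundle, and let $Q'$ be its restriction to the divisor of a general element of $P$. Then
\[
\dim PQ\ge\dim Q+\min\{d,\ \dim P+\dim Q'-2\}.
\]
The birationality hypothesis is automatic if $d<2(\dim P-1)$.
\end{lemma}

\begin{proof}
The divisor $Z$ of a general $f\in P$ consists of $d$ distinct points, none of them a base point of $Q$. By the General Position Theorem \cite[III.1]{ACGH}, $P|_Z$ is uniform of dimension $\dim P-1$. The kernel of $PQ\to\kk^Z$ contains $fQ$, and Lemma~\ref{CD}(1) bounds the image. The last assertion holds because the image curve has degree at least $\dim P-1$.
\end{proof}

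We also need special cases of the theorems of Macaulay and Gotzmann.

\begin{prop}[{\cite[\S\S4.2--4.3]{BH}}]\label{gotzmann}\leavevmode
\begin{enumerate}
\item Let $H$ be the Hilbert function of the quotient of a polynomial ring by an ideal generated in degree $i$, and suppose $H(i)\le i$. Then $H$ is nonincreasing in degrees $\ge i$. If $H(l)=H(l+1)$ for some $l\ge i$, then $H$ is constant in degrees $\ge l$.
\item The Hilbert polynomial of a one-dimensional projective scheme of degree $e$ is at least $et-\binom e2$.
\end{enumerate}
\end{prop}

\section{Existence of a curve in the small factor}\label{sec:curve}

In this section and the next, we work with the hypotheses of Theorem~\ref{bigraded} in the following form.

\begin{setup}\label{setup}
Let $A,B\subseteq\kk^\Gamma$ be uniform subspaces of dimensions $a\ge2$ and $b$, and put $\delta=2a-3$ and $D=8\delta$. Assume that
\[
b\ge60\delta^2,\qquad N\ge2b,\qquad \dim AB\le b+\delta.
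\]
We identify $\Gamma$ with its image in $\PP(A)$.
\end{setup}

A general element of $A$ is a unit of $\kk^\Gamma$. Hence every power $A^i$ is spanned by units.

\begin{lemma}\label{petridis}
There is a subspace $V\subseteq B$ such that
\[
(\dim A^DV-\dim V)+(b-\dim V)\le14\delta^2.
\]
In particular, $V\neq0$.
\end{lemma}

\begin{proof}
For $W\subseteq\kk^\Gamma$, set $\phi(W)=\dim AW-(1+1/D)\dim W$. Then $\phi(uW)=\phi(W)$ for every unit $u$. Since $A(W\cap W')\subseteq AW\cap AW'$, we also have
\[
\phi(W+W')\le\phi(W)+\phi(W')-\phi(W\cap W').
\]
Choose $V$ minimizing $\phi$ among the subspaces of $B$. For any $W$ and any unit $u$, the space $W\cap uV$ is $u$ times a subspace of $V$. So $\phi(W\cap uV)\ge\phi(uV)$, and therefore $\phi(W+uV)\le\phi(W)$. Since $A^iV$ is a sum of spaces $uV$, it follows that $\phi(A^iV)\le\phi(V)$.

With $x_i=\dim A^iV-\dim V$, this says that $x_{i+1}\le(1+1/D)x_i+x_1$. Thus
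\[
x_D\le Dx_1\big((1+1/D)^D-1\big)\le\tfrac74Dx_1.
\]
The inequality $\phi(V)\le\phi(B)$ gives $b-\dim V\le D(\delta-x_1)$, and in particular $x_1\le\delta$. Adding, we get $x_D+b-\dim V\le\frac74D\delta=14\delta^2$.
\end{proof}

\begin{lemma}\label{dichotomy}\leavevmode
\begin{enumerate}
\item A form of degree at most $D$ on $\PP(A)$ vanishes either at no more than $14\delta^2$ points of $\Gamma$, or at all but at most $14\delta^2$ points of $\Gamma$.
\item There is a subset $\Sigma\subseteq\Gamma$ with $|\Sigma|>b$ and $h_\Sigma(D)\le14\delta^2+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be as in Lemma~\ref{petridis}.

(1) After multiplying by a power of a unit in $A$, we may assume that the form $G$ has degree $D$. Let $\Gamma'$ be its set of zeros in $\Gamma$, and let $\Gamma''$ be the complement. The restriction of $A^DV$ to $\Gamma'$ has rank at least $\dim V|_{\Gamma'}$, and its kernel contains $GV\cong V|_{\Gamma''}$. Hence
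\[
\dim V|_{\Gamma'}+\dim V|_{\Gamma''}\le\dim A^DV.
\]
One of the two sets has at least $b$ points, so $V$ restricts injectively to it. Call the other one $T$. Then $\dim V|_T\le\dim A^DV-\dim V$, and so $\dim B|_T\le14\delta^2<b$. Since $B$ is uniform, $|T|\le14\delta^2$.

(2) Choose $I\subseteq\Gamma$ with $\dim V-1$ elements such that $V\to\kk^I$ is surjective. Let $f$ span the kernel, and let $\Sigma$ be the support of $f$. Since $f\in B$, we have $|\Sigma|\ge N-b+1>b$. The map $A^DV\to\kk^I$ is surjective, and its kernel contains $A^Df$, which has dimension $h_\Sigma(D)$. So $h_\Sigma(D)\le\dim A^DV-\dim V+1$.
\end{proof}

\begin{prop}\label{smallcurve}
There is a nondegenerate integral curve $Y\subseteq\PP(A)$ of degree at most $4\delta$ that contains all but at most $14\delta^2$ points of $\Gamma$.
\end{prop}

\begin{proof}
If $a=2$, take $Y=\PP(A)$. Assume that $a\ge3$, and let $\Sigma$ be as in Lemma~\ref{dichotomy}(2). By averaging, there is an $i$ with $4\delta<i\le D$ and $h_\Sigma(i)-h_\Sigma(i-1)\le4\delta$. Let $J\subseteq S=\Sym(A)$ be the ideal generated by the forms of degree $i$ vanishing on $\Sigma$, and let $Z$ be the scheme it defines. Applying Lemma~\ref{dichotomy}(1) to a general element of $J_i$ shows that $Z$ contains all but at most $14\delta^2$ points of $\Gamma$.

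Let $\ell\in A$ be general, and let $H$ be the Hilbert function of $S/(J,\ell)$. Then $H(i)=h_\Sigma(i)-h_\Sigma(i-1)\le4\delta<i$. By Proposition~\ref{gotzmann}(1), $H$ decreases strictly from degree $i$ on until it reaches a constant value $e_0\le4\delta$. So $\dim Z\le1$, the Hilbert polynomial of $Z$ has the form $e_0t+c$, and for $t\ge i$ we have
\[
\dim(S/J)_t\le h_\Sigma(i)+\sum_{l=i+1}^tH(l)\le h_\Sigma(i)+e_0(t-i)+\binom{4\delta-e_0}{2}.
\]
Apply Proposition~\ref{gotzmann}(2) to the union of the one-dimensional connected components of $Z$, if there are any. We find that the number of isolated points of $Z$ is at most
\[
h_\Sigma(i)+\binom{4\delta-e_0}{2}+\binom{e_0}{2}\le15\delta^2+8\delta^2.
\]
Thus all but at most $37\delta^2$ points of $\Gamma$ lie on integral curves $Y_1,\dots,Y_n$ whose degrees add up to at most $4\delta$.

Each $Y_l$ is cut out as a set by cones of degree $\deg Y_l$. So some form $G_l$ of that degree vanishes on $Y_l$ and at no other point of $\Gamma$. The product $G_1\cdots G_n$ has more than $14\delta^2$ zeros in $\Gamma$. Let $G_1\cdots G_l$ be the first partial product with this property. By Lemma~\ref{dichotomy}(1), it has at least $N-14\delta^2$ zeros, so $G_l$ has at least $N-28\delta^2>14\delta^2$ zeros. By the same lemma, $Y=Y_l$ contains all but at most $14\delta^2$ points of $\Gamma$. It is nondegenerate because $A$ is uniform.
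\end{proof}

\section{A bigraded Castelnuovo Lemma}

Our next task is to lift $Y$ to $\PP(A)\times\PP(B)$. Given a surjection $\mu\colon A\otimes F_0\to F_1$ of finite dimensional vector spaces, define its \defi{support} to be the closed set
\[
Z(\mu)=\{x\in\PP(A):A_xF_0\ne F_1\}.
\]
The dual of $F_1/A_xF_0$ is the space of $\beta\in F_0^*$ such that $x\otimes\beta$ annihilates the linear relations $\ker\mu$. On a curve of degree $e$ not contained in $Z(\mu)$, a maximal minor shows that $Z(\mu)$ has at most $e\dim F_0$ points. We need a bound without the factor $e$.

\begin{prop}\label{length}
Let $Y\subseteq\PP(A)$ be a nondegenerate integral curve of degree $e$ whose general hyperplane section imposes independent conditions on forms of degree $j$. Suppose that $\dim F_1/\ell F_0\le n$ for general $\ell\in A$. If $Y\not\subseteq Z(\mu)$, then
\[
|Y\cap Z(\mu)|\le\dim F_0+n(ej+1).
\]
\end{prop}

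\begin{proof}
Let $R$ be the homogeneous coordinate ring of $Y$, and let $F$ be the quotient of $R\otimes F_0$ by the submodule generated by $\ker\mu$. Its pieces of degree $0$ and $1$ are $F_0$ and $F_1$. The fiber of $\widetilde F$ at $x\in Y$ is $F_1/A_xF_0$. Hence $|Y\cap Z(\mu)|\le\dim F_i$ for $i\gg0$.

Choose $\ell\in A$ general, and put $\overline R=R/\ell R$ and $M=F/\ell F$. Then $\dim M_1\le n$ and
\[
\dim F_i\le\dim F_0+\sum_{l=0}^{i-1}\dim M_{l+1}.
\]
The hyperplane section $Z$ defined by $\ell$ consists of $e$ distinct points outside $Z(\mu)$. Let $I\subseteq\overline R$ be its saturated ideal, so that $\dim I_l=\dim\overline R_l-e$ for $l\ge j$.

We claim that $M_{l+1}=I_lM_1$ for $l>j$. For $z\in Z$ we have $M_1=A_zM_0$, and hence $M_2=A_zM_1$. Choose $G_z\in\overline R_{l-1}$ vanishing on $Z\setminus\{z\}$ but not at $z$. Then $G_zM_2=G_zA_zM_1\subseteq I_lM_1$. We also have $I_{l-1}M_2\subseteq I_lM_1$. The $G_z$ and $I_{l-1}$ together span $\overline R_{l-1}$, and $M_{l+1}=\overline R_{l-1}M_2$. This proves the claim.

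For $l\le j$, we use instead that $M_{l+1}=\overline R_lM_1$. For $i>j$ we obtain
\[
\sum_{l=0}^{i}\dim M_{l+1}\le n\Big(\sum_{l=0}^i\dim\overline R_l-e(i-j)\Big)=n\big(h_Y(i)-e(i-j)\big)\le n(ej+1),
\]
because $h_Y(i)\le ei+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bigraded}]
We use Setup~\ref{setup}, so $h=\dim AB$. Let $Y$ be as in Proposition~\ref{smallcurve}. Let $e$ be its degree, $K$ its function field and $\nu\colon\widetilde Y\to Y$ its normalization.

If $a\ge3$, then $e\le8a-12\le11(a-2)+1$. By the General Position Theorem and Lemma~\ref{CD}(1), we may take $j=11$ in Proposition~\ref{length}. The same is trivially true if $a=2$. A general $\ell\in A$ is a unit, so $\dim AB/\ell B\le\delta$, and we may take $n=\delta$ for the multiplication map $\mu\colon A\otimes B\to AB$. With these values, $n(ej+1)\le45\delta^2$.

\emph{Step 1: lifting the curve.} Evaluation at $p\in\Gamma$ is a nonzero functional on $AB$ that kills $A_pB$. So $Y\cap Z(\mu)$ has at least $N-14\delta^2>b+45\delta^2$ points. Proposition~\ref{length} forces $Y\subseteq Z(\mu)$.

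Embed $A$ in $K$ by dividing by a fixed linear form. Let $\mathcal H$ be the $K$-vector space of $\kk$-linear maps $\beta\colon B\to K$ such that $z\otimes f\mapsto z\beta(f)$ factors through $AB$. Its dimension is $\dim AB/A_xB$ for general $x\in Y$, so $\mathcal H\ne0$.

We claim that every nonzero $\beta\in\mathcal H$ is injective. Suppose that its kernel $B_0$ has dimension $b_0>0$. Since $B$ is uniform, the elements of $B_0$ have at most $b-b_0$ common zeros. Applying Lemma~\ref{CD}(1) on the remaining points gives $\dim AB_0\ge b_0+a-1$. The map $AB\to K$ kills $AB_0$, and by Lemma~\ref{CD}(2) its image has dimension at least $(b-b_0)+a-1$. Hence $\dim AB\ge b+2a-2$, contrary to our hypothesis.

If $\dim_K\mathcal H\ge2$, then any given element of $B$ is killed by some nonzero $\beta$. So $\dim_K\mathcal H=1$. A generator defines a morphism $\beta\colon\widetilde Y\to\PP(B)$ whose image $X$ is nondegenerate. By construction, every element of $\ker\mu$ vanishes on the image of $(\nu,\beta)$. Let $d=\deg\beta^*\mathcal O(1)$, and note that $d\ge b-1$.

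\emph{Step 2: counting the points on the lift.} Let $E\subseteq Y$ be the finite set where $\dim AB/A_xB\ge2$. Choose $f\in B$ general, and consider the induced surjection
\[
\mu'\colon A\otimes(B/\kk f)\to AB/Af.
\]
For $x=\nu(y)\notin E$, the dual of $AB/A_xB$ is spanned by $x\otimes\beta(y)$. So $x\in Z(\mu')$ exactly when $f$ vanishes at $\beta(y)$. In particular $Y\not\subseteq Z(\mu')$. By Bertini's Theorem, the zeros of $f$ on $\widetilde Y$ give $d$ distinct points of $Y\setminus E$. We also have $E\subseteq Z(\mu')$, because the image of $Af$ in $AB/A_xB$ has dimension at most one. Proposition~\ref{length} now gives
\begin{equation}\label{crude}
d+|E|\le b-1+45\delta^2.
\end{equation}
Therefore $|E|\le45\delta^2$. If $p\in\Gamma$ lies over a point $\nu(y)\in Y\setminus E$, then its image in $\PP(B)$ must be $\beta(y)$. At most $14\delta^2+45\delta^2$ points of $\Gamma$ are not of this kind, which proves (1).

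\emph{Step 3: the degree.} By \eqref{crude} we have $d<2(b-1)$, so $\beta$ is birational onto $X$ and $d=\deg X$. Let $T$ be as in (2), and assume first that $|T|\le a-1$. The space $P\subseteq B$ of forms vanishing on $T$ has dimension $b-|T|$ and is base point free on $\widetilde Y$. By \eqref{crude}, $d<2(\dim P-1)$. Since $d>e$, no nonzero element of $A$ vanishes at $d$ points of $\widetilde Y$.

The restriction $AB\to\kk^T$ is surjective. Its kernel contains $AP$, which maps onto the corresponding product of linear series on $\widetilde Y$. By Lemma~\ref{section} with $Q=A$,
\[
h\ge|T|+a+\min\{d,\ b-|T|+a-2\}.
\]
The second term of the minimum would give $h\ge b+2a-2$. Hence $d+|T|\le h-a$. Since $d\ge b-1$ and $h-a\le b+a-3$, this implies $|T|\le a-2$. So no admissible $T$ has $a-1$ or more elements, and (2) follows.
\end{proof}

\section{The Eisenbud--Harris conjecture}

We first show that points off a curve of small degree force its union with them to impose more conditions on quadrics.

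\begin{lemma}\label{extra}
Let $X\subseteq\PP^r$ be a nondegenerate integral curve of degree $r+\kappa$. Let $\Gamma_0$ be a set of $\tau$ linearly independent points, none of them on $X$, with $\kappa+\tau<r$. There is a partition $\Gamma_0=S\sqcup T$ such that $\langle T\rangle\cap X=\emptyset$ and
\[
h_{X\cup\Gamma_0}(2)\ge2r+1+\kappa+|S|.
\]
If $\kappa+2\tau<r$, then also $h_{X\cup\Gamma_0}(2)\ge2r+1+\kappa+|T|$.
\end{lemma}

\begin{proof}
Let $z_p$, for $p\in\Gamma_0$, be coordinates on $\langle\Gamma_0\rangle$ dual to the points of $\Gamma_0$. Choose $T\subseteq\Gamma_0$ maximal with $\langle T\rangle\cap X=\emptyset$, and let $S$ be its complement. For $p\in S$, there is a point $y_p\in X\cap\langle T\cup\{p\}\rangle$. It has $z_p\ne0$. Since $y_p\ne p$, it also has $z_{p'}\ne0$ for some $p'\in T$. The quadrics $z_p^2$ for $p\in\Gamma_0$ and $z_pz_{p'}$ for $p\in S$ are linearly independent on the set $W=\Gamma_0\cup\{y_p:p\in S\}$. Hence $h_W(2)\ge\tau+|S|$.

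Let $U$ be the space of linear forms, and let $U'\subseteq U$ consist of those vanishing on $\Gamma_0$. The quadrics in $UU'$ vanish on $W$. Apply Lemma~\ref{section} on the normalization of $X$, with $P=U$ and $Q=U'$. Here $\dim Q'\ge r-\tau$, so the restriction of $UU'$ to $X$ has dimension at least
\[
(r+1-\tau)+\min\{r+\kappa,\ 2r-1-\tau\}=2r+1+\kappa-\tau.
\]
Adding $h_W(2)$ gives the first inequality.

For the second, let $P$ be the space of linear forms vanishing on $T$, and let $Q=U$. Then $P$ is base point free on $X$, and $r+\kappa<2(\dim P-1)$. By Lemma~\ref{section}, the restriction of $PU$ to $X$ has dimension at least $2r+1+\kappa$. These quadrics vanish on $T$, and $h_T(2)=|T|$.
\end{proof}

The following result applies to every step of the Hilbert function, which is needed for Theorem~\ref{maincurves}.

\begin{thm}\label{alldegrees}
Let $\Gamma\subseteq\PP^r$ be in uniform position. Let $t\ge1$, suppose that $h_\Gamma(t+1)<|\Gamma|$, and put $\gamma=h_\Gamma(t+1)-h_\Gamma(t)-r$. Assume that
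\[
|\Gamma|\ge h_\Gamma(t+1)+\gamma+2\qquad\text{and}\qquad r\ge62(2\gamma+1)^2.
\]
Then there is a nondegenerate integral curve $X$ of degree at most $r+\gamma$ that meets $\Gamma$ and lies on every quadric through $\Gamma$. Moreover, $h_\Gamma(2)\le2r+1+2\gamma$.
\end{thm}

\begin{proof}
By Lemma~\ref{CD}(1), $\gamma\ge0$ and $h_\Gamma(t+1)\ge(t+1)r+1$. Choose $\Gamma'\subseteq\Gamma$ with exactly $h_\Gamma(t+1)+\gamma+2$ points. By uniform position, $\Gamma'$ and $\Gamma$ have the same Hilbert function in degrees at most $t+1$.

Let $B\subseteq\kk^{\Gamma'}$ be the space of linear forms, and let $A=(B^{t+1})^\perp$. These spaces are uniform, of dimensions $b=r+1$ and $a=\gamma+2$. Put $\delta=2a-3=2\gamma+1$. Since $AB$ is orthogonal to $B^t$, we have
\[
\dim AB\le|\Gamma'|-h_\Gamma(t)=b+\delta.
\]
Also $|\Gamma'|\ge2b$. Theorem~\ref{bigraded} gives a nondegenerate integral curve $X\subseteq\PP^r$, say of degree $r+\kappa$, such that $\Gamma_0=\Gamma'\setminus X$ has $\tau\le59\delta^2$ points and
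\begin{equation}\label{Tbound}
\kappa+|T|\le\gamma\quad\text{for every $T\subseteq\Gamma'$ with $\langle T\rangle\cap X=\emptyset$.}
\end{equation}
In particular, $\kappa\le\gamma$.

Suppose that $t\ge2$. Then $|\Gamma\cap X|\ge3r+3-59\delta^2>2\deg X+1$. By B\'ezout's Theorem, $\Gamma\cap X$ and $X$ lie on the same quadrics. So $h_{\Gamma\cap X}(2)=h_X(2)\le2\deg X+1<|\Gamma\cap X|$. By uniform position, $\Gamma$ lies on these quadrics too, and both assertions follow.

Suppose now that $t=1$, so that $h_\Gamma(2)=2r+1+\gamma$ and $|\Gamma'|=2r+2\gamma+3$. Let $w$ be the dimension of the restriction to $X$ of the space of quadrics through $\Gamma'$. We must show that $w=0$. We have
\[
h_{X\cup\Gamma_0}(2)=h_{X\cup\Gamma'}(2)=2r+1+\gamma+w.
\]
Since $\kappa+\tau<r$, Lemma~\ref{extra} gives a partition $\Gamma_0=S\sqcup T$ with $|S|\le\gamma-\kappa+w$ and $\langle T\rangle\cap X=\emptyset$. By \eqref{Tbound}, $|T|\le\gamma-\kappa$. Thus $\tau\le2(\gamma-\kappa)+w$.

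If $w>0$, then these quadrics cut out a $w$-dimensional space of sections of a line bundle of degree $2(r+\kappa)$ on the normalization of $X$, with at least $|\Gamma'|-\tau$ base points. Hence
\[
w\le2(r+\kappa)-(|\Gamma'|-\tau)+1=\tau-2(\gamma-\kappa)-2\le w-2,
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainpoints}]
Write $h_\Gamma(2)=2r+1+\gamma$, so that $0\le\gamma\le m-1$. Then $|\Gamma|\ge h_\Gamma(2)+\gamma+2$ and $r\ge62(2\gamma+1)^2$. Let $X$ be the curve given by Theorem~\ref{alldegrees} for $t=1$, and let $r+\kappa$ be its degree.

Let $\Gamma_0$ be any set of $\tau\le2\gamma+1$ linearly independent points that lie on all quadrics through $\Gamma$ but not on $X$. Then $h_{X\cup\Gamma_0}(2)\le2r+1+\gamma$ and $\kappa+2\tau<r$. The two inequalities of Lemma~\ref{extra} give $\tau\le2(\gamma-\kappa)$. Any $2\gamma+1$ points of $\Gamma$ are linearly independent, so
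\[
|\Gamma\setminus X|\le2(\gamma-\kappa)\le2(r+m-1-\deg X).
\]
These points lie on at most $r+m-1-\deg X$ lines.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maincurves}]
Let $C$ be the curve, and put $s=r+\alpha-1$. We assume that $C$ lies on no integral surface of degree less than $s$, and we show that $p_a(C)\le\pi_\alpha(d,r)$.

Let $C'\subseteq\PP^{n+1}$ be the embedding of $C$ by the complete series $|\mathcal O_C(1)|$, so that $n\ge r-1$. Then $C'$ lies on no integral surface $S$ of degree less than $s$ either. Indeed, the projection of such a surface to $\PP^r$ would be either a surface of degree less than $s$ containing $C$, or $C$ itself. In the second case $\deg S\ge d>s$.

Let $H$ be a general hyperplane and $\Gamma=C'\cap H\subseteq\PP^n$. Put $c_t=d-h_\Gamma(t)$. By the Uniform Position Theorem and Castelnuovo's inequality \cite[Chapter 3]{harris}, $\Gamma$ is in uniform position and $p_a(C)\le\sum_{t\ge1}c_t$. We claim that for $t\ge1$,
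\begin{equation}\label{recursion}
c_{t+1}\le\psi(c_t),\qquad\text{where }\psi(c)=\max\left\{0,\ c-s,\ \left\lfloor\frac{c-r+2}{2}\right\rfloor\right\}.
\end{equation}

Suppose that \eqref{recursion} fails, and put $\gamma=c_t-c_{t+1}-n$. Then $c_{t+1}>0$, so $\gamma\ge0$ by Lemma~\ref{CD}(1). Next, $n+\gamma=c_t-c_{t+1}<s$, so $\gamma\le\alpha-1$ and $n\ge62(2\gamma+1)^2$. Finally, $2c_{t+1}>c_t-r+2\ge c_t-n+1$, so $c_{t+1}\ge\gamma+2$. Theorem~\ref{alldegrees} therefore gives a nondegenerate integral curve $X\subseteq H$ of degree at most $n+\gamma<s$ that meets $\Gamma$ and lies on every quadric through $\Gamma$. It also gives $h_\Gamma(2)\le2n+1+2\gamma<3n$.

A nondegenerate integral variety of dimension at least two in $\PP^n$ imposes at least $(n+1)+n+(n-1)=3n$ conditions on quadrics, as one sees by taking two hyperplane sections. So $X$ is an irreducible component of the intersection of the quadrics through $\Gamma$. Since $C'$ is linearly normal, these quadrics are the restrictions to $H$ of the quadrics through $C'$. By Bertini's Theorem, $X=S\cap H$ for a two-dimensional irreducible component $S$ of the intersection of the quadrics through $C'$, and $\deg S=\deg X<s$. The general hyperplane $H$ meets $S\cap C'$, because $X$ meets $\Gamma$. Hence $C'\subseteq S$. This contradiction proves \eqref{recursion}.

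The function $\psi$ is nondecreasing. For an integer $x$ we have
\[
\psi(s+x)=\begin{cases}x&\text{if }x\ge\alpha,\\ \max\{0,\lfloor(x+\alpha+1)/2\rfloor\}&\text{if }x<\alpha.\end{cases}
\]
With $d-1=qs+\epsilon$ as in the introduction, $c_1\le d-r=(q-1)s+\epsilon+\alpha$. So the sequence $c_1,c_2,\dots$ is bounded term by term by
\[
(q-1)s+\epsilon+\alpha,\ \ \dots,\ \ s+\epsilon+\alpha,\ \ \epsilon+\alpha,\ \ \max\left\{0,\left\lfloor\tfrac{\epsilon+\alpha-r+2}{2}\right\rfloor\right\},\ \ 0,\ \ 0,\ \dots
\]
Here the last displayed maximum is at most $\alpha$, and $\psi(\alpha)=0$. The sum of this sequence is $\pi_\alpha(d,r)$.
\end{proof}

We close by showing that the exceptional points in Theorem~\ref{mainpoints} do occur.

\begin{example}\label{ex:line}
Let $m=3$ and $r\ge2250$. Project a rational normal curve of degree $r+1$ from a general point of a $3$-secant plane. The image is a smooth curve $X_0\subseteq\PP^r$ with a trisecant line $\Lambda$. It is $3$-regular by \cite{GLP}, so $h_{X_0}(2)=2r+3$. Let $\Gamma$ consist of a point $p\in\Lambda\setminus X_0$ and $2r+6$ general points of $X_0$.

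Every quadric through $X_0$ contains $\Lambda$, so $h_\Gamma(2)=2r+3$. The set $\Gamma$ is in uniform position: in degrees $1$ and $2$ this holds because the points of $X_0$ are general, and in higher degrees because $|\Gamma|\le3r+1$. By B\'ezout's Theorem, $X_0$ lies on every quadric through $\Gamma$. The proof of Theorem~\ref{mainpoints} shows that these quadrics have at most four linearly independent common points off $X$. Hence $X=X_0$ and $p\notin X$. The curve of degree $r+2$ containing $\Gamma$ is $X_0\cup\Lambda$.
\end{example}

\end{document}
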